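\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Sets attracting positive volume]{Sets attracting positive volume for generic diffeomorphisms}
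\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{quasi-attractor, Milnor attractor, generic diffeomorphism, connecting lemma}

\begin{document}

\begin{abstract}
We prove that for a $C^1$-generic diffeomorphism of a closed manifold of any dimension, the $\omega$-limit set of Lebesgue almost every point is a quasi-attractor. This is the Lebesgue measure version of Hurley's conjecture. In particular, a transitive set that attracts positive volume is Lyapunov stable, with no hyperbolicity assumption. The main step is a connecting lemma which acts on a definite proportion of the volume.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Which compact invariant sets can attract a set of positive volume? For basic sets of $C^2$ diffeomorphisms Bowen showed that only the attractors can \cite[Theorem 4.11]{B}. He also showed that this fails in class $C^1$, by constructing a horseshoe of positive volume \cite{Bo}. Alves and Pinheiro \cite{AP} removed local maximality from Bowen's theorem. They also treated dominated splittings, finding an unstable disk inside the set when it attracts a positive volume of non-uniformly expanding orbits. Without hyperbolicity there is no such theorem for individual maps. A saddle-node is the simplest counterexample, and intermingled basins \cite{Kan} give a more serious one. This gap between attraction in measure and topological attraction, discussed by Milnor in \cite{Mi}, leads one to ask what happens for generic maps.

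Generic diffeomorphisms need not have transitive attractors \cite{BLY}, and their place is taken by quasi-attractors. Hurley \cite{Hu} conjectured that generically the basins of the quasi-attractors form a residual subset of the manifold. Bonatti and Crovisier \cite{BC} proved this in the $C^1$ topology, building on \cite{Ha,MP}. However, a residual set may have zero volume. As far as we know, statements about Lebesgue almost every point were available only under extra hypotheses, for instance for Axiom~A maps, for generic surface diffeomorphisms with finitely many sinks \cite{Ar}, and for some families of wild examples \cite{Po}. In the volume preserving setting the analogous problem is covered by generic ergodicity, which was proved in \cite{ACW} for maps with positive metric entropy and is the subject of the recent preprint \cite{GE}. Those works rely on the invariance of volume.

Here we prove the Lebesgue measure version of Hurley's conjecture in the $C^1$ topology, in every dimension and with no further hypothesis. It gives a generic form of Bowen's theorem for arbitrary chain recurrence classes. It also shows that a quasi-attractor which is isolated from the other ones is a minimal attractor in the sense of Milnor. This applies to the examples of \cite{BLY}, for which the existence of a Milnor attractor was left open in \cite{Po}. We do not prove that countably many quasi-attractors attract almost every point. Note also that the closure of the union of the quasi-attractors can be Lyapunov unstable; compare \cite{Sh}.

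Connecting lemmas move one orbit, and the neighborhood of that orbit which follows it is uncontrollably small. Meanwhile the perturbation changes the fate of all other orbits that meet its support. To move a definite amount of volume, we first build at a very small scale a system in which orbits can wait for as long as we please and then leave along the unstable manifold of one of finitely many periodic orbits. The orbits that do so form a set of nearly full dimension. We use the waiting time to push volume onto this set.

Several ingredients have well known sources. Pushing volume onto a Cantor set is the idea of Bowen's example \cite{Bo}; for related results on enlarging sets by bi-Lipschitz maps see \cite{BSS,DM}. Lemma~\ref{l.pugh} is a variant of Pugh's perturbation lemma \cite{PR}, proved with the isotropic position of Barthe and Forster \cite{Ba,Fo}. The towers are of the kind used in \cite{BC}, and are built by a general position argument as in \cite{Li}. Separating exponents by small perturbations goes back to Millionshchikov \cite{Ml}. Unstable disks are obtained from hyperbolic pre-balls, as in \cite{AP}.

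\section{Statement of results}

Let $M$ be a closed Riemannian manifold of dimension $d\ge2$, with normalized volume $m$. (On the circle, generic diffeomorphisms are Morse--Smale and there is nothing to prove.) For $f\in\Diff^1(M)$ write $x\dashv y$ if for every $\eps>0$ there is an $\eps$-pseudo-orbit of positive length from $x$ to $y$, and put
$$A_f(x)=\{x\}\cup\{y: x\dashv y\}.$$
A \emph{trapping region} is an open set $W$ with $f(\overline W)\subset W$. A \emph{quasi-attractor} is a chain recurrence class which is an intersection of trapping regions. It is Lyapunov stable. Recall from \cite{Co} that a compact set which contains $A_f(x)$ for each of its points $x$ has a basis of neighborhoods made of trapping regions. A set \emph{attracts} $x$ if it contains $\omega(x)$.

\subsection{Generic diffeomorphisms}

\begin{maintheorem}\label{t.main}
There is a residual set $\mathcal R\subset\Diff^1(M)$ such that, for $f\in\mathcal R$ and Lebesgue almost every $x\in M$:
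\begin{enumerate}
\item the closure of the forward orbit of $x$ is $A_f(x)$;
\item $\omega(x)$ is a quasi-attractor.
\end{enumerate}
\end{maintheorem}

We take $\mathcal R$ invariant under $f\mapsto f^{-1}$. The next two statements follow at once.

\begin{maincorollary}
Let $f\in\mathcal R$ and let $\Lambda$ be a compact invariant set.
\begin{enumerate}
\item If $\Lambda$ attracts a set of positive volume, then it contains a quasi-attractor. If $\Lambda$ is also chain transitive, then it is a quasi-attractor, and so contains the unstable sets of all its points.
\item If $\Lambda$ is chain transitive and $m(\Lambda)>0$, then it is Lyapunov stable for both $f$ and $f^{-1}$, and $\alpha(x)=\omega(x)=\Lambda$ for almost every $x\in\Lambda$.
\end{enumerate}
\end{maincorollary}

\begin{maincorollary}
Let $f\in\mathcal R$. If a trapping region contains only one quasi-attractor $\Lambda$, then $\omega(x)=\Lambda$ for almost every $x$ in that region.
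\end{maincorollary}

\subsection{A connecting lemma for volume}
Fix $o\in M$ and $\varrho>0$. Let $H_g$ be the set of points $x$ such that either the forward $g$-orbit of $x$ enters $B(o,5\varrho)$, or $A_g(x)$ is disjoint from $\overline B(o,\varrho)$. The relation $x\dashv y$ is closed in $(g,x,y)$, so $\{(g,x):x\in H_g\}$ is open. The set $H_g$ contains the basins of the hyperbolic sinks, and all points whose orbit enters a trapping region disjoint from $\overline B(o,\varrho)$.

\begin{maintheorem}\label{t.connect}
There is $c_M>0$, depending only on $M$, with the following property. For every nonempty open set $\cU\subset\Diff^1(M)$ and every Borel set $K\subset M$, some $g\in\cU$ satisfies $m(K\cap H_g)\ge c_M\,m(K)$.
\end{maintheorem}

Let us deduce Theorem~\ref{t.main}. The function $g\mapsto m(H_g)$ is lower semicontinuous, so its continuity points form a residual set. Let $f$ be one of them and put $K=M\setminus H_f$. Any compact subset of $H_f$ lies in $H_g$ for $g$ near $f$. Theorem~\ref{t.connect} therefore gives $\limsup_{g\to f}m(H_g)\ge m(H_f)+c_Mm(K)$, whence $m(K)=0$. Letting $o$ run over a countable dense set and $\varrho$ over the positive rationals, we obtain (1).

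For almost every $x$, (1) holds at all iterates of $x$. If $z\in\omega(x)$ and $z\dashv y$, then $f^n(x)\dashv y$ for all $n$, so $y\in\omega(x)$. Since $\omega(x)$ is chain transitive, it is a quasi-attractor.

\subsection{Overview}
The rest of the paper proves Theorem~\ref{t.connect}. Section~\ref{s.steer} shows how to make volume follow a measure of nearly full dimension. Section~\ref{s.tools} collects the tools used in Section~\ref{s.markov} to build a Markov structure at a small scale. Section~\ref{s.wait} finds in this structure the periodic orbits and the measures that we need. The proof is completed in Section~\ref{s.end}.

A constant is \emph{universal} if it depends only on $M$. The letters $C$ and $c$ denote positive universal constants, which may change from line to line. A diffeomorphism is \emph{$\eps$-small} if its $1$-jet is everywhere within $\eps$ of that of the identity. We write $Jg$ for the Jacobian of $g$. All maps to be iterated satisfy $\|Dg^{\pm1}\|<D$, for a fixed $D\ge2$.

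\section{Steering volume}\label{s.steer}

Fix a smooth decomposition of $M$ into cubes, obtained by subdividing a smooth triangulation. By a \emph{dyadic cube} we mean a cube in one of its dyadic subdivisions.

\begin{lemma}\label{l.inflate}
Let $\eps$ be small, let $Q$ be a small dyadic cube, and let $A\subset Q$ be a Borel set with $m(A)<2^{-d-2}m(Q)$. There is a smooth $\eps$-small diffeomorphism $h$, supported in the interior of $Q$, with $m(h^{-1}A)\ge(1+c\eps)m(A)$.
\end{lemma}

\begin{proof}
Work in the chart of $Q$, where $m$ has nearly constant density. The maximal dyadic subcubes in which $A$ has density at least $2^{-d-1}$ cover almost all of $A$, and in each of them the density $a$ is at most $1/2$. It suffices to gain a proportion $c\eps$ of the volume in each of finitely many such cubes. Rescale one of them to the unit cube.

By Bogovski\u\i's theorem \cite{Bg} there is a vector field $X\in W_0^{1,2}$ with $\operatorname{div}X=1_A-a$ and $\|DX\|_2\le C$. Lipschitz truncation \cite{AF} gives, for each $\lambda>0$, a $C\lambda$-Lipschitz field $Y$ which vanishes on the boundary and differs from $X$ on a set of measure at most $C\lambda^{-2}$. Then $\|DX-DY\|_1\le C/\lambda$, so
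$$\int_A\operatorname{div}Y\ge a(1-a)-C/\lambda\ge c$$
for a large universal $\lambda$. By approximation we may take $Y$ smooth and compactly supported. Put $h^{-1}=\mathrm{id}+c\eps Y$ and expand the Jacobian.
\end{proof}

Fix such an $\eps$ and a number $q\ge100D$. Define $\alpha,\delta_0>0$ by $e^{2\alpha}=1+c\eps$, with $c$ as in the lemma, and $(qD)^{\delta_0}=e^{\alpha/2}$. A finite measure $\nu$ is \emph{$(L,\delta,s)$-spread} if
$$\nu(B(x,\lambda s))\le L\lambda^{d-\delta}s^d\qquad\text{for all $x\in M$ and $0<\lambda\le1$.}$$
Covering by balls, we then have for every Borel set $X$
\begin{equation}\label{e.spread}
\nu(X)\le CL\lambda^{-\delta}\,m(B(X,\lambda s)).
\end{equation}
In this section $s$ is small and $s_t=sq^{-t}$.

\begin{lemma}\label{l.steer}
Let $\nu$ be $(L,\delta_0,s)$-spread, with support $\Gamma$. Let $T\ge1$ and let $A$ be a Borel set. Suppose that for all $z\in\Gamma$:
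\begin{enumerate}
\item[(a)] $\log Jg$ oscillates by at most $\alpha$ on $B(g^tz,s_t)$, for $0\le t<T$;
\item[(b)] $A$ has relative measure at least $e^{-\alpha T/2}$ in $B(g^Tz,s_T)$.
\end{enumerate}
Then there are $\eps$-small diffeomorphisms $h_0,\dots,h_{T-1}$ such that
$$m\{x\in B(\Gamma,s):\ gh_{T-1}\cdots gh_0(x)\in A\}\ge c\,\nu(M)/L.$$
The map $h_t$ moves points by at most $s_t$. It has compact support in the union of the balls $B(g^tz,s_t)$ over those $z\in\Gamma$ for which $g^{T-t}B(g^tz,2s_t)\not\subset A$.
\end{lemma}

\begin{proof}
Let $J_t(y)$ be the supremum of $Jg^{-t}$ on $B(y,2s_t)$. By \eqref{e.spread} with $\lambda=(qD)^{-t}$,
\begin{equation}\label{e.ball}
\nu\big(g^{-t}B(y,s_t)\big)\le CLe^{\alpha t/2}J_t(y)s_t^d.
\end{equation}
By backward induction we define $h_t$, the sets $A_T=A$ and $A_t=h_t^{-1}g^{-1}A_{t+1}$, and measures $\sigma_t$ carried by $A_t$. The measure $\sigma_t$ will be obtained from $g^t_*\nu$ by moving mass a distance less than $s_t$, and its density will be at most $C_0Le^{\alpha t}J_t$, with $C_0$ universal. For $t=0$ this gives the required inequality.

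To get $\sigma_T$, spread the mass at each point $g^Tz$ uniformly over $A\cap B(g^Tz,s_T)$. The density bound follows from (b) and \eqref{e.ball}.

Given $\sigma_{t+1}$, put $\sigma'=g^{-1}_*\sigma_{t+1}$ and $A'=g^{-1}A_{t+1}$. The mass of $\sigma'$ has been moved less than $s_t/100$ from $g^t_*\nu$. Partition $M$ into dyadic cubes with diameters between $cs_t$ and $s_t/10$. In each cube $Q$ with $\sigma'(Q)>0$, apply Lemma~\ref{l.inflate} to $A'\cap Q$ if its relative measure is less than $2^{-d-2}$. Elsewhere let $h_t$ be the identity. Define $\sigma_t$ by spreading the mass $\sigma'(Q)$ uniformly over $A_t\cap Q$.

By (a), the density of $\sigma'$ on $Q$ is at most $C_0Le^{\alpha(t+2)}\inf_QJ_t$. Where Lemma~\ref{l.inflate} was applied, we gain the factor $e^{2\alpha}$, as required. In the other cubes the density of $\sigma_t$ is at most $C\sigma'(Q)/m(Q)$, and \eqref{e.ball} gives the bound.

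Finally, suppose that $g^{T-t}B(g^tz,2s_t)\subset A$. The displacements due to $h_{t+1},\dots,h_{T-1}$, pulled back to time $t$, add up to less than $s_t$. So $B(g^tz,s_t)\subset A'$, and $h_t$ is the identity on the cubes contained in this ball.
\end{proof}

The next lemma turns a sequence of perturbations into a single one.

\begin{lemma}\label{l.install}
Let $B$ be open and put $U_t=g^t(B)\setminus\bigcup_{0\le j<t}g^j(\overline B)$. Suppose that $h_t$ has compact support in $U_t$ and moves points by at most $s_t$, for $0\le t<T$. Let $\tilde g$ be equal to $gh_t$ on each of these disjoint sets $U_t$ and to $g$ elsewhere, and put $\Psi=g^{-T}gh_{T-1}\cdots gh_0$. Then $\Psi$ is supported in $B$. Moreover, $\tilde g$ is conjugate to $g\Psi$ by a diffeomorphism which is supported in $U_1\cup\dots\cup U_{T-1}$ and moves points by at most $s$.
\end{lemma}

\begin{proof}
We have $g^{-1}U_{t+1}\subset U_t$. Hence $k_t=g^{t-T}gh_{T-1}\cdots gh_t$ is supported in $U_t$. It moves points by at most $2s_t$ and satisfies $k_{t+1}gh_t=gk_t$. Since $k_0=\Psi$, the map $k=k_1\cdots k_{T-1}$ satisfies $k\tilde g=g\Psi k$.
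\end{proof}

We shall steer the volume in three legs, so we need to be able to stop and start again. A ball $B$ of radius $s'$ is \emph{good} for a measure $\sigma$ if $\sigma(B)>0$ and the multiple of $\sigma|_B$ with mass $(s')^d$ is $(L_*,\delta_0,s')$-spread. Here $L_*$ is a large universal constant.

\begin{lemma}\label{l.good}
There is $\delta\in(0,\delta_0/3)$, depending only on $\eps,D,q$ and $M$, with the following property. Let $\nu$ be $(L,\delta,s)$-spread for some $L$, and let $\nu(X)>0$. For every large $T$ there are a compact set $\Gamma\subset X\cap\supp\nu$ with $\nu(\Gamma)\ge\nu(X)/2$, and finitely many balls $B$, such that:
\begin{enumerate}
\item their radii lie between $e^{-\alpha T/4d}s_T$ and $\eps s_T/1000$, and every ball $B(g^Tz,s_T)$ with $z\in\Gamma$ contains one of them;
\item the concentric balls $B^+$ of radius $s_T/5$ have disjoint closures, and each lies in some $B(g^Tz,s_T/2)$ with $z\in\Gamma$;
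\item given $L'$, they are good for $(g')^T_*\nu'$ whenever $g'$ is sufficiently close to $g$ and $\nu'$ is an $(L',2\delta,s)$-spread measure sufficiently close to $\nu$ in the weak topology.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\sigma=g^T_*\nu$, $\mu=g^T_*m$ and $\bar s=\eps s_T/1000$. By a covering argument, $\sigma(B(y,\bar s))\ge e^{-\delta T}\mu(B(y,\bar s))$ outside a set of $\sigma$-measure at most $Ce^{-\delta T}$. Choose $\Gamma$ so that $g^T\Gamma$ avoids this set. The density of $\mu$ varies by a factor $e^{o(T)}$ on balls of radius $s_T$. So, for $y\in g^T\Gamma$ and any ball $B'\subset B(y,3\bar s)$ of radius $\lambda\bar s\le \bar s$, \eqref{e.spread} gives
$$\sigma(B')\le(eqD)^{2\delta T}\lambda^{d-\delta}\sigma(B(y,\bar s)).$$
Start with $B=B(y,\bar s)$. If some ball $B'$ centered in $B$, with radius ratio $\lambda\le1/2$, has $\sigma(B')>\lambda^{d-\delta_0}\sigma(B)$, replace $B$ by $B'$ and repeat. The product of the ratios stays above $(eqD)^{-2\delta T/(\delta_0-\delta)}$. Hence the process stops, and for small $\delta$ the final ball has radius as in (1). It is good with a universal constant.

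Choose $L_*$ much larger than that constant. Then (3) follows from weak convergence for subballs above any fixed radius, and from the $(L',2\delta,s)$-spread condition for very small subballs, since $2\delta<\delta_0$. Finally, keep the balls coming from a maximal $s_T/2$-separated subset of $g^T\Gamma$.
\end{proof}

\begin{remark}\label{r.restart}
Suppose that some mass has arrived in a good ball $B$, with an arbitrary distribution. Apply Lemma~\ref{l.steer} to the normalized measure on $B$, or to its restriction to a compact set carrying half of it. We get a set of successful points in $2B$ with measure at least $c\,m(B)$. By Fubini's theorem, some translation by at most four radii takes a universal proportion of the given mass into that set. The translation extends to an $\eps$-small diffeomorphism supported in $B^+$, which we incorporate in $h_0$. Thus a restart costs only a universal factor.
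\end{remark}

\section{Monotone maps, towers and weights}\label{s.tools}

In this section $f$ is $C^\infty$. Charts are obtained from a fixed finite atlas by composing with affine maps. A smooth map $\phi:\RR^d\to\RR^d$ is \emph{$L$-monotone} if it is the identity outside a compact set, $D\phi$ is symmetric, and $L^{-1}I\le D\phi\le LI$. This condition is invariant under conjugation by similarities.

\begin{lemma}\label{l.pugh}
Given $N\ge1$ and $x\in M$, there is a Euclidean norm on $T_xM$, within a factor $D^{CN}$ of the Riemannian one, with the following property. Take a chart whose derivative at $x$ is conformal for this norm. Let $\phi$ be $L$-monotone in this chart and supported in a small neighborhood of $x$, and suppose that its support $F$ is disjoint from its first $N$ iterates. Then there is a $CL^3/N$-small diffeomorphism $h$, supported in $\bigcup_{n<N}f^n(F)$, such that $(fh)^N=f^N\phi$ on $F$. The size of the neighborhood depends only on $f,N,L$, and $h$ tends uniformly to the identity when $\phi$ does.
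\end{lemma}

\begin{proof}
Let $T_n$ be the matrix of $Df^n(x)$ in orthonormal bases. The function $X\mapsto\sum_{n<N}\log\|XT_n^{-1}\|_{HS}$ is proper on $SL_d(\RR)$. Let $X$ minimize it. Comparison with the identity gives $\|X\|\le\sqrt d\,D^{2N}$, so $\|X^{\pm1}\|\le D^{CN}$. Our norm is $v\mapsto|Xv|$. Put
$$X_n=XT_n^{-1},\qquad P_n=\frac{X_nX_n^{\top}}{\|X_n\|_{HS}^2},\qquad W_n=\frac dN\sum_{j<n}P_j.$$
At the minimum, $\sum P_n$ is orthogonal to all traceless matrices. Hence $0=W_0\le W_1\le\dots\le W_N=I$.

Let $\phi_n=\mathrm{id}+W_n(\phi-\mathrm{id})$. Write $W=W_n$, $B=D\phi$ and $u=(D\phi_n)^{\top}v=(I-W)v+BWv$. Then $\langle u,Wv\rangle\ge|Wv|^2/L$. So $|Wv|\le L|u|$ and $|v|\le(1+L^2)|u|$. Thus $\phi_n$ is a proper local diffeomorphism of $\RR^d$, hence a diffeomorphism, and $\|D\phi_n^{-1}\|\le1+L^2$. Now
$$\phi_{n+1}\phi_n^{-1}=\mathrm{id}+\frac dNP_n(\phi-\mathrm{id})\circ\phi_n^{-1},\qquad \|X_n^{-1}P_n\|\,\|X_n\|\le1.$$
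Conjugating $\phi_{n+1}\phi_n^{-1}$ by $X_n^{-1}$ therefore gives a map whose derivative is within $CL^3/N$ of the identity. Near $x$ the derivative of $f^n$ is close to $T_n$. So we may take $h=f^n\phi_{n+1}\phi_n^{-1}f^{-n}$ on $f^n(F)$.
\end{proof}

\begin{lemma}\label{l.tower}
Let $n\ge1$ and $n'=(3d+4)n$. Let $F$ be a compact set with no periodic point of period at most $2n'$. There is a compact set $B$, which is a finite disjoint union of compact sets of arbitrarily small diameter, such that:
\begin{enumerate}
\item $B,f(B),\dots,f^n(B)$ are disjoint;
\item each $x\in F$ has $f^jx\in\operatorname{int}B$ for some $1\le j\le n'$;
\item $B$ lies in an arbitrarily small neighborhood of $\bigcup_{1\le j\le n'}f^j(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $F$ as a finite union of small compact sets, each disjoint from its first $2n'$ iterates. Starting from $B=\emptyset$, we obtain (2) on one such set $V$ at a time, keeping the other properties.

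First enlarge $B$ slightly to a set $\{\varphi\ge0\}$, with $\varphi$ a generic smooth function. By transversality, no $d+1$ distinct points of an orbit segment of length $n'$ lie in $\{\varphi=0\}$. Let $V'$ be the compact set of points of $V$ where (2) fails. Each $x\in V'$ meets $B$ at most $d$ times during $[1,n']$. So it avoids $B$ during one of the intervals $[(3l-1)n,(3l+1)n]$, $1\le l\le d+1$. This is an open condition, so $V'$ is a union of compact sets $V_l$ on which the $l$-th interval is free. Add to $B$ small neighborhoods of the sets $f^{3ln}(V_l)$.
\end{proof}

\begin{lemma}\label{l.weight}
Given $N$ and $N_2$, there are a trapping region $S$, whose closure lies in the basins of finitely many hyperbolic sinks, and a continuous function $w(x,\mathbf n)>0$ with the properties below. Here $\mathbf n$ ranges over the norms on $T_xM$ allowed by Lemma~\ref{l.pugh}.
\begin{enumerate}
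\item If $x\notin S$ and $1\le n\le N_2$, then $w(x,\mathbf n)\|Df^n(x)\|_{\mathbf n\to\mathbf n'}\ge\frac12w(f^nx,\mathbf n')$.
\item $|\log w(x,\mathbf n)-\varphi(x)|\le CN\log D$, for a continuous function $\varphi$ with $|\varphi\circ f-\varphi|\le4\log D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u(x,\mathbf n)$ be the average over $0\le j<k$ of $\log\|Df^j(x)\|$, the norm being taken from $\mathbf n$ to the Riemannian norm. Put $\psi=\frac1k\log\|Df^k\|$ and write $S_n\psi$ for its Birkhoff sums. Averaging the submultiplicativity inequalities gives, for $n\le N_2$,
$$\log\|Df^n(x)\|_{\mathbf n\to\mathbf n'}\ge u(x,\mathbf n)-u(f^nx,\mathbf n')+S_n\psi(x)-O(1/k).$$
Fix $k$ large. With $v=\frac1l\sum_{j<l}S_j\psi$ we have $\psi=v-v\circ f+\frac1lS_l\psi$.

Let $\Lambda$ be the complement of the basins of the hyperbolic sinks. An ergodic measure with only negative exponents is carried by a sink. So $\int\psi\ge0$ for all invariant measures on $\Lambda$. Hence, for $l$ large, $\frac1lS_l\psi>-1/(10N_2)$ on $\Lambda$. Then $w=e^{-u-v}$ satisfies (1) on a neighborhood of $\Lambda$. The complement of this neighborhood lies in a region $S$ as stated. For (2), take $\varphi=-u-v$ with $\mathbf n$ the Riemannian norm.
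\end{proof}

\section{A Markov structure at a small scale}\label{s.markov}

For $1\le j\le d$, let $\cC_j(t)$ be the cone of vectors $(v',v'')\in\RR^j\times\RR^{d-j}$ with $|v''|\le t|v'|$. We shall fix universal constants $\Theta$ and $R=10\Theta$, and write $\cC_j=\cC_j(\Theta)$.

A \emph{core} is a subset $Z$ of $M$ with a chart, defined on the ball of radius $400R$, in which $Z=[-\frac12,\frac12]\times\overline B^{d-1}(0,R)$. A curve in $Z$ is \emph{admissible} if it is tangent to $\cC_1$. Its \emph{height} $|\gamma|$ is the length of its projection to the first axis. A \emph{crossing} is an admissible curve of height $1$.

There will be \emph{entrance cores} $Z_i$ and \emph{state cores}. We denote by $E_i$ the ball of radius $100R$ in the chart of $Z_i$. We put $E=\bigcup E_i$, and define $E^+$ in the same way with radius $300R$. A core is \emph{captured} if it lies in the basin of a hyperbolic sink and the closure of the union of its positive iterates misses $\overline{E^+}$.

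\begin{proposition}\label{p.markov}
There is a universal $\kappa$ with the following property. Let $\cU$ be a nonempty open set and let $m(K)>0$. Suppose that no map in $\cU$ has half of $K$ in the basins of its hyperbolic sinks. Let $a>0$, let $b$ be a large integer, and let $\beta>0$ be small in terms of $b$.

Then there are a smooth $g\in\cU$, an integer $N$, and finitely many entrance and state cores with disjoint charts. Each core is either captured or \emph{expanding}. An expanding core $Z$ comes with an integer $n_Z\ge1$, a positive power $\Lambda_Z$ of $b$, and a set of state cores called its \emph{successors}. The following statements hold.
\begin{enumerate}
\item[(M1)] The sets $g^j(Z)$, $0<j<n_Z$, miss the charts of all these cores. The map $G=g^{n_Z}$ is affine near $Z$, from the chart of $Z$ to the affinely extended chart of any successor. In these charts
$$DG\,\cC_j\subset\cC_j(\Theta/2),\qquad c\Lambda_Z\le|DGe_1|\le C\Lambda_Z,\qquad |DGe_i|\le C\beta\Lambda_Z\quad(i\ge2).$$
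\item[(M2)] If $\gamma\subset Z$ is admissible and $|\gamma|=b/(3\Lambda_Z)$, then $G\gamma$ passes within distance $1/2$ of the centers of at least $cb$ successors.
\item[(M3)] There are numbers $s^i>0$, as small as we wish, such that unit vectors in the chart of $Z_i$ have Riemannian length at least $s^i$, and some unit vector $v_i\in\cC_1(\Theta/2)$ has length at most $2s^i$. If $z\in E_i$, $j\ge1$ and $g^jz\notin E^+$, then $\dist(g^jz,E)\ge s^iD^{-\kappa(j+N)}$. Also $g^j(\overline E)\cap\overline E=\emptyset$ for $1\le j\le N$.
\item[(M4)] Suppose that $A\subset E$ has relative measure at least $a$ in every $E_i$. Then the points of $K$ which enter $A$ within $\kappa N$ iterates, without having met $\bigcup_{0\le j\le N}g^j(\overline E)$ before, have measure at least $c\,a\,m(K)$.
\end{enumerate}
Except for $G$ being affine, all of this persists for maps $C^1$-close to $g$.
\end{proposition}

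The proof takes up the rest of this section. We shall collapse small Voronoi cells towards their centers, and aim each center at a core further along its orbit. A chain of such connections either closes up and produces a sink, or ends at a place where $f$ expands.

\subsection{Frames and nets}
For an orthonormal frame $\xi$ write $\xi_{[j]}=\xi_1\wedge\dots\wedge\xi_j$. Given nonzero $\omega_j\in\wedge^j\RR^d$ for $1\le j<d$, say that $\xi$ is \emph{transverse} to $\omega$ if $|\langle\xi_{[j]},\omega_j\rangle|\ge c_1|\omega_j|$ for all $j$. Approximating Haar measure and using compactness, we fix $c_1>0$ and a finite set $\cX$ of frames such that every $\omega$ is transverse to at least three quarters of them. Put $\Theta=10/c_1^2$.

Next fix a periodic, $1$-separated and $1$-dense set $\cN\subset\RR^d$, colored by $\cX\times\{\text{entrance, relay, state}\}$, such that every segment of some universal length passes within $10^{-4}/R$ of a point of each color. To obtain it, take a Poisson process with random colors on a torus of large side $n$, and delete the points which have a neighbor within distance $1$. A given segment of length $n/2$ fails the requirement, at half the distance, with probability at most $Ce^{-cn}$. Polynomially many segments approximate all the others. So some outcome works, and we complete it to a maximal $1$-separated set.

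\subsection{Pieces}
All maps to which we apply Lemma~\ref{l.pugh} will be $L$-monotone, with $L$ depending only on $b$, $\beta$ and $M$. So we can first choose $N$ such that these perturbations keep the maps of some nonempty open set inside $\cU$. Put $\kappa=100(d+1)^2$ for now. Choose a smooth $f$ in that open set whose periodic orbits of period at most $\kappa N$ are hyperbolic and semisimple, and which is linear in charts around them. We use these charts there.

Let $N_1$ be large in terms of $f,N,b$, and put $N_2=N_1+\kappa N$. Take $w$ and $S$ from Lemma~\ref{l.weight}, with $S$ containing the sinks of period at most $\kappa N$. Take a slightly larger trapping region $S'\supset\overline S$ with closure in the same basins. Let $U$ be a very small neighborhood of the orbits of period at most $\kappa N$, made of boxes $\{|x^s|,|x^u|<\text{const}\}$ in adapted norms.

Apply Lemma~\ref{l.tower} to $M\setminus U$ with $n=8(d+1)N$. Let $\cB$ be the union of the sets $f^{4Nl}(B)$, either for $0\le l\le d$ or for $d<l\le2d+1$. For one of these choices, a quarter of $K$ lies outside both the basins of the sinks and $\bigcup_{j<4N}f^j(\cB)$. Make that choice. Give each of the small compact sets that form $\cB$ a norm from Lemma~\ref{l.pugh}, and the corresponding weight $w$, both computed at one of its points.

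Visits to $\cB$ are at least $4N$ iterates apart. Since $f(\overline U)\cap\overline U\cap f^{-1}(\overline U)$ is a compact subset of $U$, Lemma~\ref{l.tower}(3) gives
\begin{equation}\label{e.deep}
\text{no $x\in\cB$ has $x,f^{-1}x,\dots,f^{-\kappa N}x$ all in $\overline U$.}
\end{equation}
A \emph{link} is a pair $(x,n)$ with $x,f^nx\in\cB$, $1\le n\le N_2$, and $f^jx\in\overline U$ for $0\le j<n-\kappa N$. Links form a compact set. By \eqref{e.deep}, at most $C$ links end at a given point. No link has $f^nx=x$. Indeed, such an orbit would have period at most $\kappa N$ or would stay in the linearizing charts, and $\cB$ avoids the linearized orbits.

For each $y\in\cB$ we can therefore rotate the chart so that the following holds. For each link ending at $y$, the longest axis of the image of the unit ball makes an angle at least $c$ with the coordinate hyperplanes, and with the bisectors of the pairs of points of $\cN$ at distance at most $10$. If $y$ is in the chart of a saddle, some vector in the sum of the eigenspaces of largest modulus makes an angle at least $c$ with the coordinate hyperplanes. Links ending near $y$ have derivatives close to those of links ending at $y$.

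Take a compact subset of $\operatorname{int}B$ that still satisfies Lemma~\ref{l.tower}(2). Cover it by $d+1$ families of very small compact sets, disjoint within each family, and move each family to a different one of the $d+1$ copies of $B$ in $\cB$. Enclose each moved set in the interior of a finite union $\Pi$ of cubes of a grid, in a rotated chart as above. Call $\Pi$ a \emph{piece}, and the moved set its \emph{kernel}. The pieces have small disjoint compact neighborhoods $\Pi^+\subset\cB$, and no link begins and ends in the same $\Pi^+$. Every point outside $U$ reaches a kernel within $\kappa N$ iterates. Pieces with $\Pi^+\cap S\neq\emptyset$ are \emph{discarded}; for them $\Pi^+\subset S'$.

The last parameter is a very small $r>0$. Rescale the chart of each remaining piece so that length $rw$ becomes $1$, and call the result \emph{cell coordinates}. In these coordinates, the map $f^n$ along a link is, on bounded sets, $C^1$-close to an affine map as $r\to0$. By Lemma~\ref{l.weight} its linear part $A$ has $\|A\|\ge c$.

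\subsection{Cells}
The points of $\cN$ in a piece are its \emph{centers}. The \emph{cell} of a center $y$ consists of the points within distance $2$ of $y$ that are closer to $y$ than to the other centers. The boundaries of the cells are the \emph{walls}. We are going to move the centers by less than a universal $\eta_0$, so small that the angles with the bisectors remain at least $c$.

Follow the orbit of a center until it reaches a kernel, and list its visits to the sets $\Pi^+$. If the center is \emph{slow}, meaning that its iterates up to time $N_1$ all lie in $U$, list only those up to time $\kappa N$. By \eqref{e.deep} there are at most $C$ visits, and each is a link. We stop the list at any visit to a discarded piece. A visit is \emph{wide} if $\|A\|\ge L_1$, and \emph{narrow} otherwise. Here $L_1$ is a large universal constant.

\emph{First move.} We move each center $y$ so that, at every wide visit, the image of $B(y,\eta_1)$ is at distance more than $10$ from the boundary of the piece. For small $r$, each visit only requires $y$ to avoid $d$ slabs of width at most $2\eta_1+C/L_1$. So this is possible with a universal $\eta_1$. For a slow center we also avoid slabs around the coordinate hyperplanes of the linearizing chart, taken in real block diagonal form. Then each coordinate is nonzero and varies by a factor at most $2$ on $B(y,\eta_1)$. All later moves will be much smaller than $\eta_1$.

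\emph{Second move.} We make the image of each center stay away from the walls at narrow visits. The walls concerned depend on at most $C$ other centers. A finite directed graph without loops and with bounded out-degree can be properly colored with a bounded number of colors. Move the centers one color at a time. A move of size $\eta$ displaces the image along a segment of length at least $c\eta$, transverse to the bisectors. So, at all narrow visits, it can put the image at distance $c\eta^2$ from the bisectors and spheres concerned. Let the size decrease so fast from one color to the next that earlier margins are at worst halved. We end with a universal margin $\eta_2$.

The \emph{landing} of a center is the first listed visit at which its image lies in a cell.

\emph{Third move.} Take a universal $\eta_3\ll\eta_2/L_1$. If the landing is wide, move the center by at most $\eta_3L_1/\|A\|\le\eta_3$, so that its image is at distance $cL_1\eta_3$ from the walls. The walls themselves move by at most $C\eta_3$. These two constants do not depend on $L_1$, so a margin remains when $L_1$ is large.

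We now have a universal $\eta>0$ such that the iterates of $B(y,\eta)$ stay at distance $\eta$ from all cells before the landing, and $y$ lands at distance $\eta$ from the walls. Fix a universal $\theta\ll\eta$, and put $L_2=2b/(c_1\theta)$. A cell is \emph{primitive} if its landing has $\|A\|\ge L_2$, and \emph{secondary} if it lands with $\|A\|<L_2$.

A center with no landing either reaches a discarded piece, or is slow and near a saddle. In the second case we create a landing. Let $\lambda>1$ be the largest rate of expansion of the saddle, and let $n_y\ge N_1-1$ be the time at which $y$ leaves $U$. By the first move, the exit times of the points of $B(y,\eta)$ differ from $n_y$ by a constant depending only on $f$ and $N$. Declare $f^{2N}B(y,3\eta/4)$ to be an \emph{auxiliary piece}. Give it a norm from Lemma~\ref{l.pugh} and cell coordinates with unit $L_3rw\lambda^{-n_y}$.

The centers of this piece have at most $C$ visits before reaching a kernel. All occur in the linearizing charts, within $\kappa N$ iterates after leaving $U$. There the weights are comparable to $w$, by Lemma~\ref{l.weight}(2), with a constant depending only on $f$ and $N$. At these visits $\|A\|$ is bounded independently of $r$. If $L_3$ is large in terms of $f,N,b$, the image of the unit ball has width more than $2L_2$ across each coordinate hyperplane. So the first move applies to the new centers, and their cells are primitive or reach a discarded piece. Finally, if $N_1$ is large in terms of $L_3$, the cell of $y$ is primitive, with $B(y,\eta/2)$ landing well inside the auxiliary piece. No other cell meets that piece before its own landing.

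\subsection{Cores}
We assign to each cell a set of \emph{allowed} frames, containing at least three quarters of $\cX$. For a primitive cell, they are the frames transverse to the most expanded $j$-vectors of $\wedge^jA$. They satisfy $|\wedge^jA\,\xi_{[j]}|\ge c_1\|\wedge^jA\|$.

For a secondary cell $Q$, let $Q'$ be the cell in which it lands. If the sequence $Q,Q',Q'',\dots$ reaches a primitive cell, proceed backwards from that cell. Choose a frame $\xi'$ allowed in $Q'$ and transverse to the images of the most expanded $j$-vectors. Allow in $Q$ the frames transverse to $(\wedge^jA^{\top}\xi'_{[j]})_j$. They satisfy
\begin{equation}\label{e.frames}
|\langle\wedge^jA\,\xi_{[j]},\xi'_{[j]}\rangle|\ge c_1^2\,\|\wedge^jA\|.
\end{equation}
In all other cells allow every frame, and choose $\xi'$ arbitrarily.

Place a core at each point of $\theta\cN$ which lies in a cell, is at distance at least $C_1\theta$ from the walls, and has an allowed frame. Here $C_1$ is large and universal, and is chosen before $\theta$. The chart of the core has axes given by its frame and unit $\theta/(1000R)$, which we call the \emph{core unit}. Its type is given by its color. Relay cores are used only in this proof. We keep an entrance core only if its piece is not auxiliary and misses $\overline{S'}$, and $|\langle\xi_1,v\rangle|\ge c_1$ for a unit vector $v$ of least Riemannian length, fixed for each piece.

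Each cell contains the ball of radius $1/3$ about its original center. Using the property of $\cN$ at both scales, we obtain the following.
\begin{enumerate}
\item[($*$)] Let $\omega$ be given. A segment of length $\ell\ge C/\theta$ in core units, lying at least $10$ cell units inside a piece, passes within $1/10$ of the centers of at least $c\ell$ state cores, and as many relay cores, with frames transverse to $\omega$.
\end{enumerate}

\emph{Fourth move.} Move the center of each secondary cell $Q$ by at most $C\theta$, so that it lands within $1/8$ of a core unit of the center of a relay core $Z'(Q)\subset Q'$ with frame $\xi'$.

\subsection{The perturbation}
For a secondary cell put $\mu_Q=c\theta/\|A\|\le\theta$, with $c$ so small that $\mu_QAQ$ has diameter less than $1/10$ of a core unit. For other cells put $\mu_Q=\theta$. In each piece consider the convex function
$$\Phi(x)=\tfrac12|x|^2+\max\Big\{0,\ \max_Q\big(2-\tfrac12(1-\mu_Q)|x-y_Q|^2\big)\Big\},$$
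where $y_Q$ is the center of $Q$. Mollify it with a radial kernel of radius $\theta$. Outside the $C\theta$-neighborhood of the walls, $\nabla\Phi$ is the homothety of center $y_Q$ and ratio $\mu_Q$ on each cell $Q$, and is the identity outside the cells.

Let $P=\operatorname{diag}(1,\beta,\dots,\beta^{d-1})$. In the chart of each core we shall choose $z$ with $|z|\le1$ and $\sigma\in[c/b,1/2]$. Mollify
$$\max\big\{\tfrac12|x|^2,\ \tfrac12\sigma\langle Px,x\rangle+\langle z,x\rangle+8R^2\big\}$$
at radius $1$. Its gradient is $z+\sigma Px$ for $|x|\le2R$, and is $x$ for $|x|\ge8R$. Let $\psi$ be the map given by these gradients. Since $\nabla\Phi$ is a homothety around each core, $\phi=\nabla\Phi\circ\psi$ is $L$-monotone, with $L$ as announced.

Realize these maps by Lemma~\ref{l.pugh}. This uses the iterates $0,\dots,N-1$ of $\cB$ for the original pieces, and $2N,\dots,3N-1$ for the auxiliary ones. By a further perturbation in the sets $f^NB(y_Q,\eta)$, whose $C^1$ size tends to $0$ with $r$, make each landing map affine on $B(y_Q,\eta/2)$. Call the result $g$. It is in $\cU$, and tends uniformly to $f$ as $r\to0$. It equals $f$ near the sinks in $S$. So $S'$ is still a trapping region in their basins, and the cores of cells that reach a discarded piece are captured.

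\subsection{Choice of the parameters}
From a core to its landing, $g$ acts by an affine map with linear part $\sigma\mu_QAP$. In each case below the frames $\xi,\xi'$ of the source and the target satisfy \eqref{e.frames}. The map $P$ sends $\cC_j$ into $\cC_j(\beta\Theta)$. A vector of this last cone lies in a $j$-plane within $C\beta$ of $\xi_{[j]}$. By \eqref{e.frames}, the image of that plane under $A$ lies in $\cC_j(\Theta/4)$. Also, the image of $e_i$, $i\ge2$, is at most $C\beta$ times as long as that of $e_1$. Both properties pass to compositions of such maps, with a universal constant, because the image of $e_1$ under the first map has a first coordinate comparable to its length.

For a core $Z$ in a primitive cell, take $z=0$. Choose $\sigma$ so that $\Lambda_Z=\sigma\theta|A\xi_1|$ is a positive power of $b$. Call a core of the landing piece \emph{compatible} with $Z$ if its frame is transverse to $(\wedge^jA\,\xi_{[j]})_j$. The successors of $Z$ are the compatible state cores.

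More generally, say that a core $Z$ is \emph{linked} if it is mapped, through relay cores and by a composition $\pi_Z$ of maps as above, into a core $Z^*$ of a primitive cell, and
$$x_1\circ\pi_Z=\text{const}\pm(\Lambda_Z/\Lambda_{Z^*})\,\ell_Z.$$
Here $\Lambda_Z$ must be a positive power of $b$, and $\ell_Z$ is a linear form with $\ell_Z(e_1)=1$. By the previous estimates $\ell_Z$ is within $C\beta$ of $x_1$. We take the core itself to be $\{|\ell_Z|\le1/2,\ |(x_2,\dots,x_d)|\le R\}$. Let $G$ be $\pi_Z$ followed by the landing map of $Z^*$, and let $Z$ inherit the compatible cores and the successors of $Z^*$. Cores of primitive cells are linked, with $\pi_Z=\mathrm{id}$.

Fix the parameters of the cores one at a time, for as long as a new core can be made linked or captured. Let $Z$ be a core that remains. Its cell $Q$ is secondary. Whatever its parameters, it is mapped into the interior of $Z'=Z'(Q)$. So $Z'$ is not captured.

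Suppose that $Z'$ is linked, and put $\Lambda_0=\Lambda_{Z'}|\ell_{Z'}(\mu_QA\xi_1)|\ge c\theta b$. If $\Lambda_0\ge2b$, we could link $Z$ by taking $z=0$ and $\sigma\Lambda_0$ a positive power of $b$. So $\Lambda_0<2b$. As $z$ runs over $[-\frac12,\frac12]e_1$, the center of $Z$, followed through $Z'$ and then by $G$, describes a segment of length comparable to $\Lambda_0$. Since $b$ is large, ($*$) shows that this segment passes near the center of a relay core $Z''$ compatible with $Z'$.

Let $F$ be the resulting affine map from $Z$ to the chart of $Z''$. If $Z''$ were linked, we could choose $z$ so that $\ell_{Z''}(F(0))=0$, and $\sigma$ comparable to $1/\Lambda_0$ so that $\ell_{Z''}(DFe_1)=\pm1$. With $\ell_Z=\pm\ell_{Z''}\circ F$ we would have $F(Z)\subset Z''$, since $R=10\Theta$ and $\beta$ is small. Then $Z$ would be linked, with $\Lambda_Z=\Lambda_{Z''}$. So $Z''$ is not linked. With $\sigma=c/b$ we can send $Z$ into the interior of $Z''$. So $Z''$ is not captured either.

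Thus every remaining core can be sent into the interior of a remaining relay core. Make these choices. Each core then leads to a cycle. Along a cycle, an affine map sends a convex body into its interior, and therefore attracts it to a hyperbolic sink. So all remaining cores become captured.

The linked entrance and state cores are our expanding cores, with $\ell_Z$ as the first coordinate. This gives (M1). The image of a curve as in (M2) is within $C\beta b$ of a straight segment of length at least $cb$. So (M2) follows from ($*$).

In (M3), the number $s^i$ equals $rw$ up to a factor $CD^{CN}$. Along $g$-orbits, the function $\varphi$ of Lemma~\ref{l.weight} changes by at most $5\log D$ per iterate. So if $z\in E_i$ and $g^jz$ is within $s^i$ of $E_{i'}$, then $s^{i'}\ge s^iD^{-C(j+N)}$. Points outside $E^+$ are at distance at least $s^{i'}$ from $E_{i'}$. Increasing $\kappa$, we get (M3).

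For (M4), take the points of $K$ outside $U$, outside the basins of the sinks of $f$, and outside $\bigcup_{j<4N}f^j(\cB)$. They have measure at least $m(K)/5$. Almost all of them first meet a piece in its interior, within $\kappa N$ iterates, and this piece misses $\overline{S'}$. Apart from a set whose measure tends to $0$ with $r$, their $g$-orbits agree with their $f$-orbits until then. Their distribution on arrival has an integrable density which does not depend on $r$. The sets $E_i$ fill a universal proportion of each cell of these pieces. Approximating the density by a continuous one and letting $r\to0$ gives (M4). The arrival density varies continuously in $L^1$ with $g$, so (M4) persists. The other properties persist by continuity. \qed

\section{Orbits that wait and then leave}\label{s.wait}

We keep the setting of Proposition~\ref{p.markov}. Local unstable manifolds will be small enough to miss $\overline{E^+}$. For a sink, the local unstable manifold is the orbit itself.

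\begin{proposition}\label{p.wait}
There is a universal $L_0$ such that, given $\delta>0$, the following holds for large $b$. Arbitrarily near $g$ there is a nonempty open set $\cV$, with a finite set $\cP$ of hyperbolic periodic orbits which persist on $\cV$ and miss $\overline{E^+}$. For $g\in\cV$ there are measures $\nu_{g,i}$ on $Z_i$, depending continuously on $g$, such that:
\begin{enumerate}
\item $\nu_{g,i}$ has mass $m(E_i)$ and is $(L_0,\delta,s^i)$-spread, and the positive iterates of its support miss $E^+$;
\item let $T\ge1$, and for each $p\in\cP$ let $O_p$ be an open set meeting $W^u_{\rm loc}(p)$. Then $\nu_{g,i}$ is a weak limit of $(L_0,2\delta,s^i)$-spread measures $\nu'$ with the following property. Every $z\in\supp\nu'$ has a time $\tau\ge T$ such that $g^\tau z\in\bigcup O_p$ and $g^jz\notin E^+$ for $1\le j\le\tau$.
\end{enumerate}
\end{proposition}

\subsection{Periodic orbits}
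A \emph{path} is a sequence $x_{j+1}=Gx_j$ in expanding state cores, each core being a successor of the previous one. A \emph{$k$-disk} of radius $\rho$ is a graph tangent to $\cC_k$ over a ball of radius $\rho$ in the first $k$ coordinates.

A compact set $W$ in the charts of the state cores is a \emph{barrier of size} $\ell<1$ if it has the following property. On any admissible curve of height at most $\ell$, and for any $t\le\ell$, the points within distance $t$ of $W$ are covered by $C$ arcs of height $Ct$. A path \emph{clears} the barrier if it stays at distance at least $\ell/b$ from $W$.

\begin{lemma}\label{l.index}
After an arbitrarily small smooth perturbation of $g$, there are at most $2d$ barriers, open sets $U_1,\dots,U_d$, numbers $\rho_k>0$, and a neighborhood $\cV$ of $g$ on which the following hold.
\begin{enumerate}
\item[(a)] Along paths that clear the barriers and avoid $U_1,\dots,U_{k-1}$, the cone $\cC_k$ is uniformly exponentially expanded. The same is true for orbits within $10\Theta\rho_k$ of such paths.
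\item[(b)] There are finitely many compact disks in the stable manifolds of hyperbolic periodic orbits of unstable dimension $k$, transverse to $\cC_k$ and with forward orbits missing $\overline{E^+}$. Every $k$-disk of radius $\rho_k/2$ centered in $U_k$ meets one of them.
\item[(c)] No infinite path that clears the barriers avoids all the sets $U_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=1$, (a) follows from (M1). Suppose that (a) holds up to $k$, and (b) up to $k-1$, on a neighborhood of the current smooth map.

Call an open ball \emph{marked} if a neighborhood of its closure has property (b), with a single stable disk which is met in its interior. Let $Y$ be the compact set of points on bi-infinite paths that clear the current barriers and avoid $U_1,\dots,U_{k-1}$ and all marked balls. Since the cones are strictly invariant, $G$ has a dominated splitting into lines over $Y$; see \cite{BG}. By (a), every ergodic measure on $Y$ has $k$ positive exponents.

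Suppose that the other exponents of such a measure are all negative, or that $k=d$. By Katok's closing lemma \cite{Ka}, almost every point is a limit of hyperbolic periodic points whose local stable manifolds converge in the $C^1$ topology to its own, and have forward orbits near the support of the measure. These manifolds are transverse to the expanded cone $\cC_k$. So the point lies in a marked ball, which is absurd.

If $k=d$, this shows that $Y$ is empty. By compactness, finitely many marked balls then give $U_d$ and (c). If $k<d$, the $(k+1)$-th exponent of every invariant measure on $Y$ is nonnegative. Fix a very small $\gamma>0$. By domination there is $n$ such that
\begin{equation}\label{e.neutral}
|DG^nv|>2(1+\gamma)^{-n}|v|\qquad\text{for nonzero $v\in\cC_{k+1}$}
\end{equation}
over $Y$. Let $U_k$ be a finite union of marked balls, so large that \eqref{e.neutral} still holds when the definition of $Y$ uses only these balls.

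Consider the forward orbits of the corresponding stable disks. They form a compact part of finitely many stable manifolds. Near the state cores their tangent vectors are nearly horizontal, by (M1). So there they form a barrier $W'$ of any sufficiently small size $\ell'$. Take a cutoff function $\chi$, supported in the charts of the expanding state cores, which vanishes near $W'$ and equals $1$ near the points of these cores at distance at least $\ell'/b$ from $W'$.

Fix independent linear forms $\zeta_1,\dots,\zeta_d$ whose kernels are transverse to $\cC_1$. The hyperplanes $\{\zeta_i\in\ell\ZZ\}$ form a barrier of size $\ell$. Let $F$ be a smooth periodic map of $\RR^d$ whose derivative is the identity at distance more than $1/(2b)$ from the hyperplanes $\{\zeta_i\in\ZZ\}$. Compose $g$ with
\begin{equation}\label{e.stair}
h(x)=x+\gamma\ell\,\chi(x)F(x/\ell),\qquad \ell\ll\ell'.
\end{equation}
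This map is $C(b)\gamma$-small for all small $\ell$. So the earlier properties persist if $\gamma$ was chosen small enough. Property (b) holds for $k$, since the new stable disks are untouched.

As $\ell\to0$, the new paths converge to old ones. Along those that clear the two new barriers, the derivative is multiplied by $1+\gamma$ at each step. So \eqref{e.neutral} gives (a) for $k+1$ along bi-infinite paths. By compactness it holds along finite paths, near them, and for nearby maps.
\end{proof}

Let $\cP$ consist of the periodic orbits in (b) and the sinks which attract the captured cores. We also need to know that the maps \eqref{e.stair} cause little distortion.

\begin{lemma}\label{l.ratio}
Let $J'\subset J$ be admissible arcs that follow a sequence of successors for $n$ steps, with $|G^nJ'|\ge b^{-2}|G^nJ|$. Then $|J'|/|J|$ and $|G^nJ'|/|G^nJ|$ differ by a factor at most $2$. Given $n_*$, the same holds with factor $3$ for $n\le n_*$ and all maps in $\cV$, if $\cV$ is small enough.
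\end{lemma}

\begin{proof}
By induction on $n$, the ratio of the heights is at least $b^{-2}/4$ at all times. Let $u,u'$ be the chords of the two arcs at some time. The displacement in \eqref{e.stair} has size at most $C\gamma\ell$ and second derivative at most $C(b)\gamma/\ell$. So $h$ multiplies $u$ and $u'$ by a common matrix near the identity, up to relative errors $C(b)\gamma\min(|u|/\ell,\ell/|u|)$. Since $|u|$ grows geometrically, the sum of all these errors is at most $C(b)$ times the sum of the numbers $\gamma$.

By (M1), the common linear maps contract angles in $\cC_1$ by a factor $C\beta$. They change the logarithm of the ratio of heights by a small multiple of the angle between the chords. So the total change is small. The last assertion follows by continuity.
\end{proof}

Choose $n_*$ so that $n_*$ backward steps reduce every height below $b^{-2}$ times the least barrier size.

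\subsection{The measures}
If $Z_i$ is captured, let $\nu_{g,i}$ be the appropriate multiple of $m|_{Z_i}$. Otherwise consider the straight crossings of $Z_i$ in the direction $v_i$ through the points $(0,y)$, $|y|\le1$. On each we build a tree of arcs, called \emph{nodes}, whose root is the crossing. Each node $J$ has a \emph{time} $t$, and $G^tJ$ is an admissible curve in a core $Z$.

If $Z$ is captured, we stop. If $|G^tJ|>b/\Lambda_Z$, the children of $J$ are the $b$ subarcs whose images under $G^t$ have equal height. If $|G^tJ|=b/\Lambda_Z$, consider the successors whose centers are at a distance $e<2$ from the image under $G$ of the middle third of $G^tJ$. The children of $J$ are the subarcs that $G^{t+1}$ maps onto crossings of these cores. In every case there are at most $Cb$ children.

Let $\psi:\RR\to[0,1]$ be continuous, equal to $0$ up to $1$ and to $1$ from $2$ on, and positive in between. The \emph{weight} of a child $J'$ is the product of the numbers
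\begin{equation}\label{e.weight}
\psi\left(\max\left\{\frac{\sqrt b\,|G^jJ'|}{\ell},\ \frac{\dist(G^jJ',W)-\ell/b}{|G^jJ'|}\right\}\right)
\end{equation}
over the barriers $(W,\ell)$ and the times $1\le j\le t$. In the last case above we also multiply by $\psi(3-e)$. Only children of positive weight are kept.

\begin{lemma}\label{l.children}
Every node which is not in a captured core has at least $cb$ children of weight $1$.
\end{lemma}

\begin{proof}
Fix a barrier and a time $j$, and put $\lambda=|G^jJ|$. Suppose first that $\lambda\le\ell/\sqrt b$. Let $J^*$ be the first ancestor of $J$, possibly $J$ itself, with this property. It has positive weight, so $\dist(G^jJ^*,W)>\ell/b+|G^jJ^*|$. By Lemma~\ref{l.ratio}, its proper descendants have less than half its height at time $j$. So \eqref{e.weight} equals $1$ for them.

Now let $\lambda>\ell/\sqrt b$. By Lemma~\ref{l.ratio}, the children have heights comparable to $\lambda/b$ at time $j$. So \eqref{e.weight} equals $1$ unless $\lambda\le C\ell\sqrt b$. This leaves at most $C$ values of $j$, since heights grow by a factor at least $cb$ per step. For each of them, the definition of a barrier shows that \eqref{e.weight} is less than $1$ for at most $C(1+\lambda/\ell)(1+\ell/\lambda)\le C\sqrt b$ children. We conclude by (M2).
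\end{proof}

Give the root mass $1$, and divide the mass of each node among its children in proportion to their weights. Where the tree stops, spread the mass uniformly. The transition probabilities are at most $C/b$. Passing through a core with $\Lambda_Z=b^k$ takes $k$ generations, so by (M1) a node of generation $n$ has length between $(Cb)^{-n}$ and $(C/b)^n$. The density at generation $n$ is therefore at most $C^n$. Taking the least $n$ with $(C/b)^n\le\lambda$, we see that the limit measure gives every interval of length $\lambda\le1$ a mass at most
\begin{equation}\label{e.frost}
C\lambda^{1-\delta},
\end{equation}
provided $b$ is large in terms of $\delta$.

Let $\nu_{g,i}$ be $m(E_i)$ times the average of these measures over $y$. It depends continuously on $g$, because the weights do. By (M3), a line in the direction $v_i$ which meets a Riemannian ball $B$ of radius $\lambda s^i$ meets it in chart length at most $2\lambda$, and meets $2B$ in chart length at least $\lambda/2$. Hence $\nu_{g,i}(B)\le C\lambda^{-\delta}m(2B)$. Almost every point either reaches a captured core, or generates an infinite path that clears the barriers. This proves item (1) of Proposition~\ref{p.wait}.

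\subsection{Leaving}
We prove item (2). Fix $g\in\cV$ and $\nu=\nu_{g,i}$. Points that reach a captured core already have the required property, so we leave their mass where it is.

For any other typical point $x$, let $k$ be the least index such that its path visits $U_k$ infinitely often. It exists by Lemma~\ref{l.index}(c). Consider the $k$-plane through $x$ spanned by $v_i,e_2,\dots,e_k$. By Lemma~\ref{l.index}(a), for $\rho\le4\rho_k$ and all large $t$, the point $x$ has a neighborhood $V_t(x,\rho)$ in this plane which $G^t$ maps onto a $k$-disk of radius $\rho$ centered at $G^tx$. These are the hyperbolic pre-balls of \cite{AP}. The intermediate images have diameter at most $C'\rho$, and $V_t(x,\rho)$ has diameter at most $e^{-\chi t}$. Here $C'$ and $\chi>0$ do not depend on $x$.

Suppose that $G^tx\in U_k$. By Lemma~\ref{l.index}(b) and the inclination lemma, $G^tV_t(x,\rho_k)$ contains a disk of uniform radius whose points reach some $O_p$ without meeting $E^+$. Going back a bounded number of steps, we get the same conclusion with any smaller $\rho$ in place of $\rho_k$. The uniform radius then depends on $\rho$.

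Given a small $\rho$ and a large $t_0\ge T$, choose measurably such a time $t(x)\ge t_0$, and let $H(x)\subset V_{t(x)}(x,\rho)$ be the preimage of that disk. Define $\nu'$ by spreading the mass at $x$ uniformly over $H(x)$. Then $\nu'\to\nu$ as $t_0\to\infty$. The property required in (2) holds on an open set of full $\nu'$-measure, and we may restrict $\nu'$ to a large compact subset of it. It remains to show that $\nu'$ is spread. This needs care, because $\chi$ may be very small.

The \emph{label} of a node is the list of cores and height intervals that defines it. Let $I$ be a straight crossing in the direction $v_i$, and let $z\in I\cap V_t(x,\rho)$. The iterates of $x$ stay a definite distance from the ends of their height intervals. So, for small $\rho$, the point $z$ lies in an arc $J_w\subset I$ with the same label $w$ as the node of $x$ that crosses a core at time $t$. We say that this node is \emph{seen} from $I$.

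\begin{lemma}\label{l.compare}
Given $\varsigma>0$, the following holds for small $\rho$ and all $t$ and $I$. There are numbers $\bar p(w)$, bounding the masses of all nodes with label $w$ that are seen from $I$, such that the density $\sum_w\bar p(w)1_{J_w}/|J_w|$ has integral at most $Ce^{\varsigma t}\lambda^{1-\delta}$ on every interval of length $\lambda$.
\end{lemma}

\begin{proof}
We claim that, at each time $j\le t$, the crossings through $G^jx$ and $G^jz$ are uniformly close when $\rho$ is small. Join two of their points with the same height by a chord. The preimages of this chord lie outside $\cC_1$. By (M1), such chords grow by at most $C\beta\Lambda_Z$ per step, while admissible curves grow by at least $c\Lambda_Z$. Going back $n$ steps, we find that the chord has length at most $C'\rho(\max\Lambda_Z)^n+C(C\beta)^n$. Choose $n$ large and then $\rho$ small. For $j<n$, use that the two initial crossings are parallel and close. This proves the claim.

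The transition probabilities at a node depend only on its last $n_*+1$ images, since the other factors \eqref{e.weight} equal $1$. The dependence is uniformly continuous, by Lemma~\ref{l.children}. For each initial part of a label and each continuation by one generation, take the supremum of the transition probabilities over the ancestors of nodes seen from $I$. By the claim, these suprema add up to at most $1+\varsigma'$ over the continuations, where $\varsigma'\to0$ as $\rho\to0$. Each is at most $C/b$. Let $\bar p(w)$ be their product along $w$. The number of generations is at most a fixed multiple of $t$. So the argument for \eqref{e.frost} applies, with the extra factor $e^{\varsigma t}$.
\end{proof}

Fix $k$, $t$, one of the $k$-planes, and a point $z$ in it, with label $w$ on its line. Let $X$ be the set of points $x$ of this plane with these values of $k$ and $t(x)$ and with $z\in H(x)$. If $x_0\in X$, put $V=V_t(x_0,4\rho)$. It contains $V_t(x,\rho)$ for all $x\in X$.

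Since $DG$ is uniformly continuous and the cones are contracted, for small $\rho$ the map $G^t$ distorts $k$-volume on $V$, and length along our lines in $V\cup J_w$, by at most $C''e^{\varsigma t}$. Here $C''$ denotes constants independent of $t$ and $t_0$. Each line that meets $X$ therefore meets $V$ in length at least $e^{-\varsigma t}|J_w|/C''$. So these lines have transverse measure at most $C''e^{\varsigma t}m_k(V)/|J_w|$, where $m_k$ is $k$-volume. Each of them gives $X$ a mass at most $\bar p(w)$. Moreover $m_k(H(x))\ge e^{-\varsigma t}m_k(V)/C''$ for $x\in X$. Hence the part of $\nu'$ with these values of $k$ and $t$ has density at most $C''e^{2\varsigma t}\bar p(w)/|J_w|$ at $z$. By Lemma~\ref{l.compare}, it gives a ball $B$ of radius $\lambda s^i$ a mass at most $C''e^{3\varsigma t}\lambda^{d-\delta}$.

The times $t$ with $e^{-\chi t}\le\lambda s^i$ together contribute at most $\nu(2B)$ to $\nu'(B)$. The other times contribute at most $C''\lambda^{d-\delta-4\varsigma/\chi}$, and there are none unless $\lambda s^i<e^{-\chi t_0}$. Taking $\varsigma=\chi\delta/8$ and then $t_0$ large, we conclude that $\nu'$ is $(L_0,2\delta,s^i)$-spread for a universal $L_0$. This proves Proposition~\ref{p.wait}. \qed

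\section{Connecting the volume}\label{s.end}

We use two known results. The first is \cite[Th\'eor\`eme 1.1]{BC} together with \cite{CMP}; see also \cite[\S1.1]{BC}.

\begin{theorem}\label{t.generic}
For generic $f\in\Diff^1(M)$, if $x\dashv y$ then every neighborhood of $x$ has a positive iterate which meets any given neighborhood of $y$. Moreover, the closure of the unstable manifold of each periodic orbit is Lyapunov stable, and hence contains $A_f(x)$ for each of its points $x$.
\end{theorem}

These properties are invariant under conjugacy. The second result is Hayashi's connecting lemma, in the form given in \cite[\S2, Th\'eor\`eme 2.1]{BC}. There an open coordinate cube is divided in a standard way into countably many smaller cubes, called \emph{tiles}.

\begin{theorem}\label{t.box}
Given $f$ and $\eps$, there are an integer $n$ and an atlas with the following property. Let $Q$ be a tiled cube in a chart, disjoint from its first $n$ iterates. Let $(x_i,y_i)$, $1\le i\le l$, be pairs of points of $Q$, each pair lying in one tile. Then there are an $\eps$-small $h$, supported in $\bigcup_{j<n}f^j(Q)$, and indices $1=i_0<\dots<i_u=l+1$, such that $(fh)^n(x_{i_v})=f^n(y_{i_{v+1}-1})$ for $0\le v<u$.
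\end{theorem}

We call such a cube a \emph{box}. A pseudo-orbit with jumps inside its tiles can thus be shortened to one with no jump there. The new pseudo-orbit leaves the iterates of $Q$ only through points $f^n(y_i)$, and elsewhere consists of parts of the old one.

We now prove Theorem~\ref{t.connect}. The plan is to connect the orbits in $\cP$ to $B(o,5\varrho)$ and to steer volume towards these connections. Steering could destroy the connections, so it is done in three legs. The first two gather the volume into a great many small balls. The connections are then chosen to miss most of these balls.

\subsection{Constants}
Shrink $\cU$ so that the bound $D$ holds on it. Choose $\eps$ and a nonempty open set $\cU_0$ whose elements stay in $\cU$ when composed with ten $\eps$-small maps. Put $q=100D^{\kappa(\kappa+3)}$, and let $\alpha,\delta$ be as in Section~\ref{s.steer}.

By Baire's theorem we may shrink $\cU_0$ so that Theorem~\ref{t.box} holds with one and the same $n$ for a dense set of maps in $\cU_0$. We may also assume that, for these maps and their neighbors, the logarithm of the Jacobian oscillates by less than $\alpha$ on balls of some fixed radius.

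If some map in $\cU_0$ has half of $K$ in the basins of its hyperbolic sinks, we are done. Otherwise apply Propositions~\ref{p.markov} and~\ref{p.wait} in $\cU_0$. Take the numbers $s^i$ smaller than that fixed radius and than $\varrho$. Take $a=c/(2L_0)$, with $c$ as in Lemma~\ref{l.steer}. Fix $g\in\cV$.

Let $z\in\supp\nu_{g,i}$ and $y\in B(g^tz,s^iq^{-t})$. By (M3) and the choice of $q$,
\begin{equation}\label{e.free}
\begin{gathered}
g^{-t}y\in E_i,\qquad g^{j}y\notin\overline E\quad\text{for }-t<j\le0,\\
g^jy\notin\overline E\quad\text{for }0\le j\le\kappa t,\ \text{ if }t>N.
\end{gathered}
\end{equation}
So perturbations supported in these balls can be combined by Lemma~\ref{l.install}, with $B=E$. They do not affect the orbit segments in (M4) before these enter $E$.

Put $l=\#\cP+1$ and $T_*=\kappa N+l(n+1)+1$.

\subsection{The first leg}
Take $T_1>T_*$ large. For each $\nu_{g,i}$, Lemma~\ref{l.good} gives good balls at time $T_1$, which we call the \emph{first balls}. Apply Lemma~\ref{l.steer} with their union as the target. We obtain a map $g_1$ such that $g_1^{T_1}$ sends a proportion $a$ of each $E_i$ into the first balls. By (M4) there is a compact set $K_1\subset K$, with $m(K_1)\ge c\,m(K)$, whose points enter $E$ within $\kappa N$ iterates and reach a first ball $T_1$ iterates later.

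All this is stable under very small changes of $g$. So we may assume that Theorem~\ref{t.box} holds for $g_1$ with the integer $n$.

\subsection{Boxes}
Let $E'$ be the open set of points of $E$ that do not return to $\overline E$ within $T_*$ iterates of $g_1$. The sets $g_1^{-j}(E')$, $0\le j\le T_*$, are disjoint. The entry points of $K_1$ lie in $E'$. Let $\mu$ be the image of $m|_{K_1}$ under the entry map. It is absolutely continuous. We measure subsets of $g_1^{-j}(E')$ by pushing them forward to $E'$ and applying $\mu$.

Let $\varsigma$ be very small compared with $m(K_1)/l$, and put $j_k=T_*-(k-1)(n+1)$. For $k=1,\dots,l$, use Vitali's theorem to choose finitely many small boxes \emph{of generation $k$} in $g_1^{-j_k}(E')$, with disjoint closures, and a finite number $P_k$ of \emph{selected} tiles in them. We require that:
\begin{enumerate}
\item the interiors of the selected tiles of generation $k$ carry all the mass but $k\varsigma$;
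\item the closure of each box of generation $k+1$ lies in the image under $g_1^{n+1}$ of the interior of a selected tile of generation $k$, and has mass less than $\varsigma/P_k$;
\item the first $n$ iterates of each box have diameter less than $\varrho$.
\end{enumerate}
A perturbation given by Theorem~\ref{t.box} in one of these boxes is supported on points that enter $E$ after more than $\kappa N$, and at most $T_*$, iterates. The orbits we are steering are never in this position.

\subsection{The second leg}
Take $T_2$ very large. In each first ball, apply Lemma~\ref{l.good} to $g^{T_1}_*\nu_{g,i}$, with $X$ that ball, $s$ its radius and $T=T_2-T_1$. This gives the \emph{second balls} $B$ and their enlargements $B^+$. By Lemma~\ref{l.steer} and Remark~\ref{r.restart}, we obtain a map $g_2$ and a compact set $K_2\subset K_1$, with $m(K_2)\ge c\,m(K_1)$, whose points reach a second ball $T_2$ iterates after entering $E$.

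By \eqref{e.free}, $g_2=g_1$ on the sets $g_1^{-j}(E')$, $0\le j\le T_*$. Also, the $g_2$-orbits of $K_2$ do not return to $E$ during the $T_2+T_*$ iterates after their entry. So, up to their arrival in the second balls, they miss the supports of the box perturbations.

The diameters of the sets $g_2^{-T_2}(\overline{B^+})$ tend to $0$ as $T_2\to\infty$. Keep only the second balls for which $g_2^{-T_2-j_l}(\overline{B^+})$ lies in the interior of a selected tile of generation $l$. For large $T_2$ this loses mass at most $(l+1)\varsigma$. We also take $T_2$ so large that $D^{T_2}$ times the radius of any $B^+$ is much smaller than $\dist(E,M\setminus E^+)$.

Put
$$\Sigma=\bigcup_{-T_*\le j<T_2}g^j(\overline E).$$
This compact set contains the supports of the first two legs and of the box perturbations. It also contains the orbits of $K_2$ before their arrival. It misses the orbits in $\cP$.

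\subsection{The connections}
We now treat the orbits in $\cP$, at most one for each generation of boxes. Write $\hat g$ for the current map, starting from $g_2$. All boxes of generation $1$ are \emph{available}.

At stage $k$, first make an arbitrarily small change so that $\hat g$ satisfies the conclusion of Theorem~\ref{t.generic}. We can keep it equal to $g_1$ on the boxes of generation $k$ and their first $j_k-1$ iterates. Indeed, these compact sets are disjoint, so any nearby map is conjugate, by a diffeomorphism near the identity, to one with this property.

Suppose that for some untreated $p\in\cP$ there is a pseudo-orbit from $W^u_{\rm loc}(p)$ to $B(o,3\varrho)$, each of whose jumps lies in the interior of a selected tile of an available box of generation $k$. Let it start outside $\Sigma$. If it ends in one of the first $n$ iterates of such a box, prolong it until it leaves them. By deleting loops, we may assume that it visits the interior of each selected tile of these boxes at most once. Apply Theorem~\ref{t.box} in each available box of generation $k$. We get a true orbit in $W^u(p)$ which reaches $B(o,4\varrho)$. Record this orbit up to that time, together with its whole past, and declare $p$ treated.

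The recorded orbit meets the closures of at most $P_k$ of the boxes of generation $k+1$ that come from available boxes. Declare the other such boxes available. This loses mass at most $\varsigma$. Later box perturbations do not touch the recorded orbit, and we take the later small changes so small that its continuation keeps these properties. Go on to stage $k+1$.

At some stage $k\le l$ no such $p$ exists, and we stop. Keep the second balls for which $\hat g^{-T_2-j_k}(\overline{B^+})$ lies in an available box. Let $\Omega$ be the union of their enlargements $B^+$. They receive at least half of $K_2$, and the recorded orbits miss $\overline\Omega$.

\begin{lemma}\label{l.trap}
Each untreated $p\in\cP$ lies in an open set $W_p$, with closure disjoint from $\overline B(o,2\varrho)$, which is a trapping region for $\hat g\Psi$ whenever the diffeomorphism $\Psi$ is supported in $\Omega$.
\end{lemma}

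\begin{proof}
Let $F$ be the smallest set that contains $\overline{W^u(p)}$, contains $A_{\hat g}(x)$ for each of its points $x$, and contains each kept $\overline{B^+}$ that it meets. By Theorem~\ref{t.generic}, it is the union of $\overline{W^u(p)}$ and finitely many sets $\bigcup_{x\in\overline{B^+}}A_{\hat g}(x)$. So it is compact.

Suppose that $F$ meets $B(o,3\varrho)$. By Theorem~\ref{t.generic} again, there is a pseudo-orbit from $W^u_{\rm loc}(p)$ to $B(o,3\varrho)$, each of whose jumps lies in an arbitrarily small neighborhood of a kept $\overline{B^+}$. Shift all its segments back by $T_2+j_k$ iterates, and prolong the last one. The jumps now lie inside selected tiles of available boxes. This contradicts the fact that we stopped.

So we may take for $W_p$ a trapping region for $\hat g$ which contains $F$, and whose closure misses $\overline B(o,2\varrho)$ and the kept balls $\overline{B^+}$ not contained in $F$. The map $\Psi$ preserves each $B^+$, and hence preserves $W_p$.
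\end{proof}

\subsection{The third leg}
Let $O$ be the open set of points whose $\hat g$-orbit reaches $B(o,4\varrho)\cup\bigcup W_p$ at some positive time, without meeting $\overline\Omega$ at any positive time up to then. For each $p\in\cP$, treated or not, choose a small open set $O_p$ which meets $W^u_{\rm loc}(p)$ and has closure in $O$. Take it so near $p$ that its next $T_*$ iterates miss $E^+$.

Let $g'$ be the map obtained from $g$ by making only the arbitrarily small changes of the previous subsection. Then $g'\in\cV$ is as close to $g$ as we wish, and $g'=\hat g$ outside an arbitrarily small neighborhood of $\Sigma$. Apply Proposition~\ref{p.wait}(2) to $g'$ and the sets $O_p$, with a very large lower bound for the times $\tau$. By Lemma~\ref{l.good}(3), the second balls are good for the resulting measures $(g')^{T_2}_*\nu'$.

Let $B$ be a kept ball, with radius $s$, and put $s_t=sq^{-t}$. Let $y=(g')^{T_2}z\in B$, with $z\in\supp\nu'$. For $0\le t\le\tau-T_2$, the iterates of $(g')^ty$ at relative times in $(-T_2,T_*]$ miss $E^+$. By the choice of $T_2$, it follows that $\hat g=g'$ on the ball of radius $2s$ about this point, and that this ball misses $\Sigma$. For $t\ge1$ it also misses $\overline\Omega$, because $\overline\Omega\subset(g')^{T_2}(E)$. Hence
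\begin{equation}\label{e.third}
B(\hat g^ty,2s_t)\subset\hat g^t(B^+)\setminus\bigcup_{0\le j<t}\hat g^j(\overline\Omega)\qquad\text{for }t\le\tau-T_2.
\end{equation}
Since $\overline{O_p}\subset O$ and $\tau$ is very large, we also have
\begin{equation}\label{e.done}
B(\hat g^ty,2s_t)\subset\hat g^t(O)\qquad\text{for }t\ge\tau-T_2.
\end{equation}

Apply Lemma~\ref{l.steer} and Remark~\ref{r.restart} to $\hat g$ in each kept ball, with $A=\hat g^T(O)$ and $T$ large. Hypothesis (a) holds up to time $\tau-T_2$ because $\hat g=g'$ there, and afterwards because $s_t$ is very small. Hypothesis (b) holds because $O$ is open. By \eqref{e.done}, the perturbations are supported in the balls \eqref{e.third}, apart from the translations, which are supported in the sets $B^+$. So they do not affect the orbits of $K_2$ before their arrival, and Lemma~\ref{l.install} applies with $B=\Omega$.

We obtain a map $\tilde g\in\cU$ which is conjugate to some $\hat g\Psi$, with $\Psi$ supported in $\Omega$. The conjugacy is the identity on $\Omega$ and moves points by less than $\varrho$. A universal proportion of $K_2$ arrives at points $x$ with $\Psi(x)\in O$. The $\hat g\Psi$-orbit of such a point enters $B(o,4\varrho)$ or some $W_p$. By Lemma~\ref{l.trap}, its $\tilde g$-orbit enters either $B(o,5\varrho)$ or a trapping region disjoint from $\overline B(o,\varrho)$. Therefore
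$$m(K\cap H_{\tilde g})\ge c\,m(K_2)\ge c_M\,m(K),$$
with $c_M$ universal. This proves Theorem~\ref{t.connect}, and with it Theorem~\ref{t.main}. \qed

\end{document}
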